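\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\bs}{\mathbf{s}}

\begin{document}
\title{Contact non-squeezing, intermediate cylinders, and Farey fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for all sufficiently large $r\le R$, when a contact isotopy can squeeze the prequantized ball $B^{2n}(R)\times S^1$ into $B^{2n-2d}(r)\times\R^{2d}\times S^1$. This is possible if and only if $[r,R]$ contains no fraction with denominator less than $n/d$. The integer obstruction of Eliashberg, Kim and Polterovich and Chiu's theorem for balls are thus the two ends of a hierarchy of fractional obstructions. The squeezings come from a Lusternik--Schnirelmann argument which uses a different torus action for each denominator. The obstruction is an Euler class in the integral cohomology of a cyclic group. We also show that the classification fails at small scales: the fraction $6/5$ is never an obstruction when $d\ge1$.
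\end{abstract}
\maketitle

\section{Introduction and Results}

Let $n\geq2$ and equip $Y:=\C^n\times S^1$, $S^1=\R/\Z$, with the contact form $dt+\lambda$, where $\lambda$ is the radial Liouville form on $\C^n$. For $U\subset\C^n$ put $\widehat U:=U\times S^1$. Following \cite{EKP}, a bounded subset of $Y$ \emph{can be squeezed} into an open set if some compactly supported contact isotopy moves its closure into that set. We are concerned with the domains
\begin{equation}
B^{2n}(R):=\{\pi|z|^2<R\},\qquad Z_d(r):=B^{2n-2d}(r)\times\C^d,\qquad 0\leq d<n.
\end{equation}
Thus $Z_0(r)$ is a ball and $Z_{n-1}(r)$ is the usual cylinder. In symplectic geometry the number $d$ plays no role: by \cite{Gromov}, $B^{2n}(R)$ embeds into $Z_d(r)$ if and only if $R\le r$. In contact geometry the following is known for $r\leq R$.
\begin{itemize}
\item If $[r,R]$ contains an integer then $\hB^{2n}(R)$ cannot be squeezed into $\hZ_{n-1}(r)$, by Eliashberg, Kim and Polterovich \cite[Theorem 1.2]{EKP}. Sandon \cite{Sandon} and Albers and Merry \cite{AM} derive this from contact capacities with integer values.
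\item If $R<1$ then $\hB^{2n}(R)$ can be squeezed into $\hZ_0(r)$ \cite[Theorem 1.3]{EKP}.
\item If $r\geq1$ then $\hB^{2n}(R)$ cannot be squeezed into $\hZ_0(r)$. This is due to Chiu \cite{Chiu}; other proofs are in \cite{Fraser,FSZ}.
\end{itemize}
In \cite[Section 1.1]{EKP} it is asked what happens between consecutive integers. Chiu's theorem might suggest that the integers are an artifact of the first proofs, and that all of Gromov's rigidity survives above scale one. Our main result shows that what survives is a discrete set of barriers, which depends on the ratio $n/d$.

\begin{Thm}\label{thm:main}
Let $1\le d<n$ and $n^{n^2}\le r\le R$. Then $\hB^{2n}(R)$ can be squeezed into $\hZ_d(r)$ if and only if the interval $[r,R]$ contains no fraction $k/q$ with $1\le q<n/d$.
\end{Thm}

If we read $n/0=\infty$, the case $d=0$ becomes Chiu's theorem. For $d\geq n/2$ only the integers occur. Fractional barriers appear as soon as $d<n/2$.

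\begin{Ex}
Take $n=3$, $d=1$ and a large integer $m$. The ball $\hB^6(m+0.99)$ can be squeezed into $B^4(m+0.51)\times\C\times S^1$, and $\hB^6(m+0.49)$ can be squeezed into $B^4(m+0.01)\times\C\times S^1$. But $\hB^6(m+0.51)$ cannot be squeezed into $B^4(m+0.49)\times\C\times S^1$. For $n=4$ and $d=1$ there are further barriers at $m+\frac13$ and $m+\frac23$.
\end{Ex}

Let $c_d(U)$ be the infimum of all $r$ such that the bounded set $U\subset Y$ can be squeezed into $\hZ_d(r)$. This number is monotone under inclusion and invariant under compactly supported contact isotopies. Theorem \ref{thm:main} can be rephrased as follows.

\begin{Cor}
For $1\le d<n$ and $R\ge n^{n^2}$ we have
\begin{equation}
c_d\big(\hB^{2n}(R)\big)=\max_{1\le q<n/d}\frac{\lfloor qR\rfloor}{q}.
\end{equation}
\end{Cor}

Next let $P_r:=\{\operatorname{Im}z_n=0,\ \pi|z|^2\geq r\}$ be a wall with a round hole. Allais' contact camel theorem \cite{Allais} says that a prequantized ball of capacity $R$ cannot pass through the hole if an integer lies strictly between $r$ and $R$. Nevertheless, camels larger than the hole pass through it in all dimensions and at arbitrarily large scales.

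\begin{Cor}
Suppose that $n^{n^2}\le r\le R$ and that $[r,R]$ contains no fraction with denominator less than $n$. Let $K\subset\{\operatorname{Im}z_n<0\}$ be a closed round ball of capacity $R$. Then a contact isotopy with compact support in $Y\setminus\widehat{P_r}$ moves $\widehat K$ into $\{\operatorname{Im}z_n>0\}$.
\end{Cor}

\begin{proof}
Hamiltonian isotopies of $\C^n$ lift to $Y$, so we may assume that $K$ is centered on the imaginary $z_n$-axis, far from the wall. By Theorem \ref{thm:main} with $d=1$ we can move $\widehat K$, away from the wall, into the prequantization of $\overline{B^{2n-2}(r')}\times D$, where $r'<r$ and $D$ is a closed disc. An area preserving isotopy makes $D$ thin in the real direction. Then we translate through the hole.
\end{proof}

The two halves of Theorem \ref{thm:main} are proved separately. Write $j:=n-d$ and $\C^n=\C^j\times\C^d\ni(z,w)$.

\begin{Thm}\label{thm:squeezing}
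Let $1\le d<n$ and $(j+1)3^j\le r\le R$. If $[r,R]$ contains no fraction with denominator less than $n/d$, then $\hB^{2n}(R)$ can be squeezed into $\hZ_d(r)$. The isotopy can be taken with support in $\{\pi|w|^2\leq2\}$.
\end{Thm}

In particular, Theorem \ref{thm:main} remains true with $\C^d$ replaced by $B^{2d}(R')$ for any $R'>R$.

For $\rho\in(0,\infty)^n$ let $E_\rho:=\{\sum_i\rho_i\pi|z_i|^2<1\}\subset\C^n$, and for an integer $k\geq1$ put
\begin{equation}
e_k(\rho):=\prod_{i=1}^n\lfloor k\rho_i\rfloor!\;u^{\lfloor k\rho_i\rfloor}\ \in\ \Z[u]/(ku)=\mathrm H^*(B(\Z/k);\Z).
\end{equation}

\begin{Thm}\label{thm:euler}
Suppose that $\widehat{E_\rho}$ can be squeezed into $\widehat{E_{\rho'}}$, and that none of the numbers $k\rho_i$, $k\rho_i'$ is an integer. Then $e_k(\rho')$ divides $e_k(\rho)$.
\end{Thm}

\begin{Cor}\label{cor:obstruction}
Let $k/q\in[r,R]$ with $1\le q<n/d$. Assume that $q=1$, or that $k$ does not divide $((q-1)!)^n$. Then $\hB^{2n}(R)$ cannot be squeezed into $\hZ_d(r)$.
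\end{Cor}

\begin{proof}
Suppose there is a squeezing. By compactness it squeezes $\widehat{E_\rho}$ into $\widehat{E_{\rho'}}$, where all $\rho_i$ are slightly smaller than $q/k$, the first $j$ of the $\rho'_i$ are slightly larger than $q/k$, and the other $\rho_i'$ are smaller than $1/k$. Then $e_k(\rho)=((q-1)!)^nu^{n(q-1)}$ is non-zero by assumption, whereas $e_k(\rho')$ is a multiple of $u^{jq}$. Since $dq<n$ we have $jq>n(q-1)$. This contradicts Theorem \ref{thm:euler}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $n^{n^2}\ge n3^{n-1}\ge(j+1)3^j$, so Theorem \ref{thm:squeezing} applies. If $k/q\geq n^{n^2}$ and $q<n$, then $k>((q-1)!)^n$, so Corollary \ref{cor:obstruction} applies.
\end{proof}

\begin{Rmk}
The use of cyclic symmetry in this problem goes back to Chiu \cite{Chiu}, following Tamarkin, and to Fraser \cite{Fraser}. For a prime numerator $k$, Corollary \ref{cor:obstruction} follows from Zhang's computation of his contact capacities of convex toric domains \cite{Zhang}. Theorem \ref{thm:euler} is an integral version of these arguments. We need it because Theorem \ref{thm:main} involves all numerators.

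The main new ingredient is Theorem \ref{thm:squeezing}. Its proof uses the twisting map of \cite{EKP}. The elementary displacements are McDuff's probes \cite{McDuff}, and the idea of combining several of them to stay inside a prescribed toric region is related to the extended probes of \cite{ABM}.
\end{Rmk}

Here is why $n/d$ appears. The part of the ball that sticks out of $\hZ_d(r)$ lies close to $S^{2j-1}\times\{0\}\times S^1$, and so it lies over $\C\mathrm P^{j-1}$. For each denominator $l<n/d$ and each coordinate $w_a$ there is a two-torus action, and an equivariant isotopy can remove the part over one cell of $\C\mathrm P^{j-1}$. There are at least $j$ such actions, one for each cell. The absence of fractions in $[r,R]$ allows us to order them so that no step undoes an earlier one. The difficulty is that these isotopies also move points in $\C\mathrm P^{j-1}$. Section \ref{sec:displacement} controls this motion, and this is where we use that $r$ is large.

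\subsection{Small scales}
We have not tried to optimize the bound $n^{n^2}$, but it cannot be replaced by $1$.

\begin{Thm}\label{thm:small}
Let $1\le d<n$ and $R>0$. Suppose that $R$ is not a fraction with denominator less than $n/d$, or that $R=6/5$. Then $\hB^{2n}(R)$ can be squeezed into $\hZ_d(R)$ by arbitrarily $C^\infty$-small isotopies.
\end{Thm}

Thus for $n\geq6$ and $d=1$ the expected barrier at $6/5$ is missing. The reason is that the Borsuk--Ulam theorem fails for $\Z/6$. By Theorem \ref{thm:small} and Corollary \ref{cor:obstruction}, the classification for $r=R$ holds at all scales with finitely many exceptions. We do not obtain a complete answer for $1<r<R$ when $r$ is small. Theorem \ref{thm:small} is proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The symplectization}
Let $W:=\C^n\times S^1\times\R\ni(z,t,p)$ with the Liouville form $\Lambda:=\lambda+p\,dt$. The symplectization of $Y$ is $SY=\{p>0\}$, with projection $(z,t,p)\mapsto(z/\sqrt p,t)$ and scaling action $c\cdot(z,t,p)=(\sqrt c\,z,t,cp)$. We identify subsets of $Y$ with the cones over them. A function is \emph{homogeneous} if it is multiplied by $c$ under scaling. Compactly supported contact isotopies of $Y$ correspond to Hamiltonian isotopies of $SY$ generated by homogeneous functions whose support has compact projection to $Y$. These isotopies preserve $\Lambda$.

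Our sign convention is $\iota_{X_H}d\Lambda=-dH$. Thus $\pi|z_i|^2$ generates $z_i\mapsto e^{2\pi i\tau}z_i$, and $p$ generates $t\mapsto t+\tau$.

We will often cut off a Hamiltonian by its own integrals. Suppose that $H,f_1,\dots,f_m$ Poisson commute and have complete flows. Then the flow of $\chi(f_1,\dots,f_m)H$ is complete and preserves all these functions. It moves each point along the flow of $H$ with speed $\chi$, and along the flow of $f_i$ with speed $H\partial_i\chi$.

\subsection{Twisting}
Let $h$ be the quadratic Hamiltonian of a unitary circle action $R_\theta$ on $\C^m$. The diffeomorphism
\begin{equation}\label{eq:twist}
\C^m\times T^*S^1\to\C^m\times T^*S^1,\qquad (P,\theta,p)\mapsto\big(R_{-\theta}P,\ \theta,\ p+h(P)\big)
\end{equation}
preserves $\lambda+p\,d\theta$, because the pullback of $\lambda$ is $\lambda-h\,d\theta$.

\subsection{The reduced spaces}\label{sub:M}
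Let $\kappa\geq1$ be an integer. On $\C^j\times\C\ni(z,w)$ put
\begin{equation}
x_i:=\pi|z_i|^2,\qquad X:=x_1+\dots+x_j,\qquad y:=\pi|w|^2,\qquad\mu:=X-\kappa y.
\end{equation}
The circle action generated by $\mu$ is free on $\{\mu>0\}$. Let $M_\kappa:=\{\mu=\kappa\}/S^1$, a line bundle over $\C\mathrm P^{j-1}$. The functions $x_i$ and $y$ descend to $M_\kappa$, where $X=\kappa(1+y)$. Taking $z_i$ real and positive identifies $\{z_i\neq0\}\subset M_\kappa$ symplectically with
\begin{equation}\label{eq:chart}
\Big\{\sum_{i'\neq i}x_{i'}<\kappa(1+y)\Big\}\subset\C^{j-1}\times\C.
\end{equation}
Scaling and reduction give a map $\{\mu>0\}\to M_\kappa$. It preserves the ratios $x_i/X$, and the function $y$ on $M_\kappa$ pulls back to $\kappa y/\mu$. A compactly supported Hamiltonian $H$ on $M_\kappa$ extends uniquely to a homogeneous $S^1$-invariant function $\widetilde H$ on $\{\mu>0\}$. The flow of $\widetilde H$ preserves $\mu$ and covers the flow of $H$.

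\section{Displacement with controlled support}\label{sec:displacement}

This section is purely symplectic. On $\C^{m'}\times\C^{m''}\times\C\ni(z',z'',w)$ write $X':=\pi|z'|^2$, $X'':=\pi|z''|^2$, $y:=\pi|w|^2$, and
\begin{equation}
\xi':=\frac{X'}{1+y},\qquad\xi'':=\frac{X''}{1+y}.
\end{equation}

\begin{Prop}\label{prop:disjoin}
Let $m',m'',\sigma',\sigma''\geq0$ be integers and let $S>0$. Put
\[
A:=\{\xi'\le\sigma',\ y\le S\},\qquad B:=\{\xi''\le\sigma'',\ y\le S\}.
\]
There is a Hamiltonian with compact support in $\{\xi'+\xi''\le\sigma'+\sigma''+3^{m'+m''+1}-3\}$ whose time-one map $\varphi$ satisfies $\varphi(A)\cap B=\emptyset$.
\end{Prop}

The point is that the bound on the support does not depend on $S$. A translation in $w$ separates $A$ from $B$, but it drags points through $\{w=0\}$, where $\xi'$ and $\xi''$ grow by a factor of up to $1+S$. We will correct this by conjugation, first in $z'$ and then in $z''$. The following definitions allow us to treat both steps at once.

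\begin{Def}
A \emph{fibre} is a space $F=\C^{m'}\times\C\ni(z',w)$ together with the following data.
\begin{enumerate}
\item A Hamiltonian $G$ on $F$ with complete flow $g_\tau$ such that, for some constant $a$ and all $P\in F$, $\tau\in\R$,
\[
|\tau|-|w(P)|-a\le|w(g_\tau P)|\le|\tau|+|w(P)|+a.
\]
\item Subsets $D_0\subset D_1\subset\dots$ of $F$, invariant under rotations of $w$, such that $g_\tau(D_i)\subset D_{i+1}$ for all $i$ and $\tau$.
\end{enumerate}
The \emph{standard fibre} is $F=\C$, with $D_i=\C$ and a linear function $G_0$ generating a translation of unit speed.
\end{Def}

Fix a fibre $F$. On $\C^m\times F$ let $X:=\pi|z|^2$, where $z\in\C^m$, and let $\xi:=X/(1+y)$. We call the sets $\{X\le c\}$ \emph{tubes}. A symplectomorphism $\Psi$ of $\C^m\times F$ is \emph{tame} if it changes $|w|$ by a bounded amount, and if both $\Psi$ and $\Psi^{-1}$ map every tube into some tube. It has \emph{length at most $N$} if $\Psi^{\pm1}(\C^m\times D_i)\subset\C^m\times D_{i+N}$ for all $i$. Compositions of tame maps are tame, and length is subadditive. Put
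\begin{equation}
C_m:=3(2^m-1),\qquad N_m:=\tfrac12(3^m-1).
\end{equation}

\begin{Lemma}\label{lem:neck}
Let $F$ be a fibre and let $m,\sigma\geq0$ be integers.
\begin{enumerate}
\item For every $c>0$ there is a tame symplectomorphism $\Psi$ of $\C^m\times F$, of length at most $N_m$, which is the identity on $\{\xi\le\sigma\}$ and maps $\{X\le c\}$ into $\{\xi\le\sigma+C_m\}$.
\item For every $S>0$ there is a Hamiltonian $H$ on $\C^m\times F$, supported in $\{\xi\le\sigma+C_m\}$, with complete flow $h_\tau$ and the following properties. Each $h_\tau$ has length at most $2N_m+1$ and changes $|w|$ by at most $|\tau|$ plus a constant. Moreover $|w|\circ h_\tau\to\infty$ as $\tau\to\infty$, uniformly on $\{\xi\le\sigma,\ y\le S\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use induction on $m$. For $m=0$ statement (1) holds with $\Psi=\id$.

\textbf{Step 1.} We show that (1) implies (2) for the same $m$. Put $c:=\sigma(1+S)$, and let $\Psi$ be given by (1) for the tube $\{X\le c+1\}$. Choose $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,c]$ and to $0$ on $[c+1,\infty)$, and set
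\[
H:=(\chi(X)G)\circ\Psi^{-1}.
\]
The flow of $\chi(X)G$ rotates $z$ and acts on $F$ by $g_{\chi(X)\tau}$, so it has length at most $1$. The set $\{\xi\le\sigma,\ y\le S\}$ is fixed by $\Psi$ and contained in $\{X\le c\}$. All assertions of (2) follow.

\textbf{Step 2.} We show that (1) and (2) for $m-1$ imply (1) for $m$. Write $z=(\bar z,z_m)$, and let $\bar X$ and $\bar\xi$ refer to $\bar z$. Let $\Psi_1$ be the map given by (1) for $m-1$, extended by the identity in $z_m$. It is tame, it is the identity on $\{\xi\le\sigma\}$, and for some $c_1$
\begin{equation}\label{eq:first}
\Psi_1(\{X\le c\})\subset\{\bar\xi\le\sigma_1,\ X\le c_1\},\qquad\sigma_1:=\sigma+C_{m-1}.
\end{equation}
Put $v:=\sigma_1+C_{m-1}+2$ and $\mu:=X-vy$. On $\{z_m\ne0\}$ let $\theta:=\arg(z_m)/2\pi$. By \eqref{eq:twist} the map
\[
(z,z',w)\mapsto\big(e^{-2\pi i\theta}\bar z,\ z',\ e^{2\pi iv\theta}w,\ \theta,\ \mu\big)
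\]
identifies $\{z_m\neq0\}$ symplectically with $\{\bar X<\mu+vy\}\subset\C^{m-1}\times F\times T^*S^1$.

Let $H$ be the Hamiltonian on $\C^{m-1}\times F$ given by (2) for $\sigma_1$ and $S=c_1$. It is supported in $\{\bar X\le(v-2)(1+y)\}$. Choose $\beta:\R\to[0,1]$ equal to $0$ on $(-\infty,v-1]$ and to $1$ on $[v,\infty)$. On the support of $\beta(\mu)H$ we have
\[
\pi|z_m|^2=\mu+vy-\bar X\geq1.
\]
Hence $\beta(\mu)H$ extends by zero to a smooth function on $\C^m\times F$ with complete flow. Let $\Psi_2$ be its time-$\tau$ map.

The map $\Psi_2$ preserves $\mu$, and in the twisted coordinates it acts on $\C^{m-1}\times F$ by $h_{\beta(\mu)\tau}$. The sets $D_i$ are rotation invariant, so $\Psi_2$ has length at most $2N_{m-1}+1$. It is supported in $\{\mu\geq v-1\}\subset\{\xi\geq v-1\}$, so it is the identity on $\{\xi\le\sigma\}$. It is also tame. Indeed, $\mu$ and $y$ are bounded on the intersection of a tube with $\{\mu\geq0\}$. They remain bounded after applying $\Psi_2^{\pm1}$, and therefore so does $X=\mu+vy$.

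Consider a point $P$ in the right hand side of \eqref{eq:first}. If $\mu(P)\le v$, then the same holds at $\Psi_2(P)$, and so $\xi\le v$ there. If $\mu(P)\geq v$, then $z_m(P)\neq0$ and $y(P)\le c_1$, and $P$ is moved by $h_\tau$. For large $\tau$, independent of $P$, we then have $y\geq c_1\geq\mu$ at $\Psi_2(P)$, and hence $X\le(v+1)y$. Since $v+1=\sigma+C_m$ and $3N_{m-1}+1=N_m$, the map $\Psi:=\Psi_2\circ\Psi_1$ satisfies (1).
\end{proof}

We now use Lemma \ref{lem:neck} for the standard fibre to construct a fibre whose flow keeps $\xi'$ under control.

\begin{Lemma}\label{lem:fibre}
Let $m',\sigma',L\geq0$ be integers and let $S>0$. There are a fibre structure $(G,D_\bullet)$ on $F=\C^{m'}\times\C$, a function $\Theta\geq0$ with complete flow which Poisson commutes with $G$, and numbers $b_0,\dots,b_{L-1}\ge0$, such that
\begin{gather}
\{\xi'\le\sigma',\ y\le S\}\subset D_0,\qquad D_i\subset\{\xi'\le\sigma'+iC_{m'}\}\quad\text{for }i\le L,\\
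D_i\subset\{\Theta\le b_i\}\subset\{\Theta\le b_i+1\}\subset D_{i+1}\quad\text{for }i<L.\label{eq:nested}
\end{gather}
\end{Lemma}

\begin{proof}
View $F$ as the product of $\C^{m'}$ with the standard fibre. We construct tame maps $\Phi_0,\dots,\Phi_L$ of $F$ and sets
\[
D_i=\{\xi'\le\sigma'+iC_{m'},\ X'\le c_i\},\qquad 0\le i\le L,
\]
starting with $\Phi_0=\id$ and $c_0=\sigma'(1+S)$. Given $\Phi_i$ and $D_i$, choose $b_i$ with $\Phi_i^{-1}(D_i)\subset\{X'\le b_i\}$. The set $\Phi_i(\{X'\le b_i+1\})$ lies in a tube. By Lemma \ref{lem:neck}(1) there is a tame map $\Psi_i$ which sends it into $\{\xi'\le\sigma'+(i+1)C_{m'}\}$ and is the identity on $\{\xi'\le\sigma'+iC_{m'}\}$. Put $\Phi_{i+1}:=\Psi_i\circ\Phi_i$, and choose $c_{i+1}\geq c_i$ so large that $\Phi_{i+1}(\{X'\le b_i+1\})\subset D_{i+1}$.

The maps $\Psi_i,\Psi_{i+1},\dots$ are the identity on $D_i$. Hence $\Phi:=\Phi_L$ satisfies
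\[
\Phi^{-1}(D_i)\subset\{X'\le b_i\},\qquad\Phi(\{X'\le b_i+1\})\subset D_{i+1}\qquad\text{for }i<L.
\]
Set $G:=G_0\circ\Phi^{-1}$, $\Theta:=X'\circ\Phi^{-1}$, and $D_i:=F$ for $i>L$. Then \eqref{eq:nested} holds. Since $g_\tau$ preserves $\Theta$, it maps $D_i$ into $D_{i+1}$. The estimates for $|w|\circ g_\tau$ hold because $\Phi$ is tame.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:disjoin}]
Put $N:=N_{m''}$ and $c:=\sigma''(1+S)$. Let $F$ be the fibre of Lemma \ref{lem:fibre} with $L=2N+1$. Let $\Psi$ be the map of $\C^{m''}\times F$ given by Lemma \ref{lem:neck}(1) for $\sigma''$ and the tube $\{X''\le c+1\}$. Choose cutoff functions $\chi''$ and $\chi'$, equal to $1$ on $[0,c]$ and $[0,b_N]$, and vanishing on $[c+1,\infty)$ and $[b_N+1,\infty)$, respectively. Let $f_\tau$ be the flow of $\chi''(X'')\chi'(\Theta)G$. Then $h_\tau:=\Psi\circ f_\tau\circ\Psi^{-1}$ is the flow of
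\[
H:=\big(\chi''(X'')\chi'(\Theta)G\big)\circ\Psi^{-1}.
\]
The support of $H$ lies in $\Psi(\{X''\le c+1\})\cap\Psi(\C^{m''}\times D_{N+1})$. On this set $\xi''\le\sigma''+C_{m''}$ and $\xi'\le\sigma'+(2N+1)C_{m'}$. Moreover
\[
C_{m''}+3^{m''}C_{m'}\le3^{m''+1}2^{m'}-3\le3^{m'+m''+1}-3.
\]

We claim that $h_\tau(B)\cap A=\emptyset$ for large $\tau$. Suppose that $P\in B$ and $h_\tau(P)\in A$. Then $\Psi(P)=P$ and $X''(P)\le c$. Since $A\subset\C^{m''}\times D_0$, we have
\[
f_\tau(P)=\Psi^{-1}(h_\tau P)\in\C^{m''}\times D_N\subset\{\Theta\le b_N\}.
\]
As $f_\tau$ preserves $\Theta$ and $X''$, both cutoff functions are equal to $1$ along the orbit of $P$. Thus $f_\tau$ moves the $F$-component of $P$ by $g_\tau$. It follows that $|w(h_\tau P)|\geq\tau-a'$, with $a'$ independent of $P$ and $\tau$. For large $\tau$ this contradicts $h_\tau(P)\in A$.

So $h_{-\tau}(A)\cap B=\emptyset$. The support of $H$ meets each set $\{y\le\mathrm{const}\}$ in a compact set. We can therefore cut off $H$ at large values of $y$ without changing the trajectories of points of $A$ during the time interval $[-\tau,0]$.
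\end{proof}

\begin{Cor}\label{cor:cell}
Let $\kappa\geq(j+1)3^j$, $1\le i\le j$ and $S>0$. There is a compactly supported Hamiltonian on $M_\kappa$ whose time-one map $\varphi$ has the following property. If $y\le S$ at both $P$ and $\varphi(P)$, and
\[
x_1+\dots+x_{i-1}\le\tfrac{i-1}{j+1}X\ \text{ at }P,\qquad\text{then}\qquad x_1+\dots+x_i\le\tfrac i{j+1}X\ \text{ at }\varphi(P).
\]
\end{Cor}

\begin{proof}
Use the chart \eqref{eq:chart} with $z'=(z_1,\dots,z_{i-1})$ and $z''=(z_{i+1},\dots,z_j)$. It is the set $\{\xi'+\xi''<\kappa\}$, and on it $\xi'=\kappa X'/X$ and $\xi''=\kappa X''/X$. Put
\[
\sigma':=\Big\lceil\kappa\,\frac{i-1}{j+1}\Big\rceil,\qquad\sigma'':=\Big\lceil\kappa\Big(1-\frac i{j+1}\Big)\Big\rceil.
\]
Then $\sigma'+\sigma''+3^j-3<\kappa$. So the Hamiltonian of Proposition \ref{prop:disjoin} has compact support in the chart, and it extends by zero to $M_\kappa$. If $z_i(P)=0$ then $P$ is fixed and the claim is clear. Otherwise $P\in A$, hence $\varphi(P)\notin B$. Thus $X''>(1-\frac i{j+1})X$ at $\varphi(P)$, which gives the claim.
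\end{proof}

\section{Squeezing between consecutive fractions}

In this section we prove Theorem \ref{thm:squeezing}. After increasing $R$ slightly we may assume that $r<R$. We work on $SY$, with $x_i=\pi|z_i|^2$ and $X=x_1+\dots+x_j$ as before, and with $y_a:=\pi|w_a|^2$ for $1\le a\le d$.

Let $Q$ be the largest integer less than $n/d$. Then $dQ\geq j$. For $1\le l\le Q$ consider the affine function $c\mapsto lc-\lfloor lr\rfloor$ on $[r,R]$. By assumption no point of $[r,R]$ has denominator at most $Q$. So these $Q$ functions take values in $(0,1)$, and no two of them agree at any point. We can therefore label them $\nu_s(c)=l_sc-\kappa_s$, $1\le s\le Q$, in such a way that
\begin{equation}
1=:\nu_0>\nu_1>\dots>\nu_Q>\nu_{Q+1}:=0\qquad\text{on }[r,R].
\end{equation}
Note that $\kappa_s\geq\lfloor r\rfloor\geq(j+1)3^j$. Each of $\nu_1,\dots,\nu_Q$ has slope at least $1$, and hence
\begin{equation}\label{eq:gap}
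\nu_s(R)-\nu_{s+1}(r)>R-r\qquad\text{for }0\le s\le Q.
\end{equation}
For $\bs=(s_1,\dots,s_d)\in\{0,\dots,Q\}^d$ put $|\bs|:=\sum_as_a$ and
\begin{equation}
U_\bs:=\Big\{X+\sum_a\nu_{s_a}(R)\,y_a\le Rp\Big\},\qquad O_\bs:=\Big\{X+\sum_a\nu_{s_a+1}(r)\,y_a\geq rp\Big\}.
\end{equation}
The set $U_{\mathbf 0}$ is the closure of $\hB^{2n}(R)$, and every $O_\bs$ contains the complement $\{X\geq rp\}$ of $\hZ_d(r)$.

\begin{Prop}\label{prop:induction}
If $|\bs|\le j$, then a contact isotopy with compact support in $\{\sum_ay_a\le2p\}$ moves $U_{\mathbf0}$ to a set $K\subset U_\bs$ such that
\begin{equation}\label{eq:thin}
x_1+\dots+x_{|\bs|}\le\frac{|\bs|}{j+1}X\qquad\text{on }K\cap O_\bs.
\end{equation}
\end{Prop}

\begin{proof}
For $\bs=\mathbf0$ there is nothing to prove. Suppose that $K$ has been constructed for $\bs$, and that $\bs'$ is obtained from $\bs$ by raising the entry $s_a$ from $s-1$ to $s$. Abbreviate $\kappa:=\kappa_s$, $l:=l_s$, $y:=y_a$, and set
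\begin{gather*}
\mu:=X-\kappa y,\qquad\eta:=p-ly,\qquad y^\perp:=\sum_{b\neq a}y_b,\\
\Sigma_R:=\sum_{b\ne a}\nu_{s_b}(R)y_b,\qquad\Sigma_r:=\sum_{b\ne a}\nu_{s_b+1}(r)y_b.
\end{gather*}
Then $0\le\Sigma_r\le y^\perp$, and $\Sigma_R-\Sigma_r\geq(R-r)y^\perp$ by \eqref{eq:gap}. The numbers $g:=\nu_{s-1}(R)-\nu_s(R)$ and $g':=\nu_s(r)-\nu_{s+1}(r)$ are positive. From the identity $X+\nu_s(c)y-cp=\mu-c\eta$ we obtain
\begin{align*}
U_\bs&=\{\mu+\Sigma_R+gy\le R\eta\},&U_{\bs'}&=\{\mu+\Sigma_R\le R\eta\},\\
O_\bs&=\{\mu+\Sigma_r\geq r\eta\},&O_{\bs'}&=\{\mu+\Sigma_r-g'y\geq r\eta\}.
\end{align*}
In particular $U_\bs\subset U_{\bs'}$ and $O_{\bs'}\subset O_\bs$. The two larger sets $U_{\bs'}$ and $O_\bs$ are defined in terms of $\mu$, $\eta$ and the $y_b$ with $b\neq a$.

Subtracting the defining inequalities shows that on both $U_\bs\cap O_\bs$ and $U_{\bs'}\cap O_{\bs'}$
\[
\min\{g,g'\}\,y+(R-r)y^\perp\le(R-r)\eta.
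\]
If $\eta\le0$ this forces $y=0$ and then $\eta=p>0$, which is absurd. Hence on both sets
\begin{equation}\label{eq:range}
\eta>0,\qquad y^\perp\le\eta,\qquad(r-1)\eta\le\mu\le R\eta,\qquad\frac{\kappa y}\mu\le S:=\frac{\kappa(R-r)}{(r-1)\min\{g,g'\}}.
\end{equation}

Let $H$ be the Hamiltonian on $M_\kappa$ given by Corollary \ref{cor:cell} for $i=|\bs'|$ and this $S$. Let $\widetilde H$ be its homogeneous extension from Section \ref{sub:M}. Choose a smooth function $\chi$ on $\R\times[0,\infty)$, supported in $[1,2R]\times[0,2]$ and equal to $1$ near $[r-1,R]\times[0,1]$. On $\{\eta>0,\ \mu>0\}$ define
\begin{equation}\label{eq:step}
\chi\Big(\frac\mu\eta,\frac{y^\perp}\eta\Big)\,\widetilde H\big(z,e^{2\pi ilt}w_a\big).
\end{equation}
On the support of this function, $X$, $y$, $y^\perp$ and $p$ are bounded by a constant times $\eta$, and $\eta\le p$. Also $y+y^\perp\le y+2\eta\le2p$ there. So \eqref{eq:step} extends by zero to a homogeneous Hamiltonian on $SY$, and it generates a contact isotopy with the required support. Let $\Phi$ be its time-one map, and put $K':=\Phi(K)$.

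By \eqref{eq:twist}, replacing $(w_a,p)$ with $(e^{2\pi ilt}w_a,\eta)$ is a symplectic change of coordinates. In the new coordinates we see that $\Phi$ preserves $\mu$, $\eta$ and all $y_b$ with $b\neq a$. We also see that, near $\{r-1\le\mu/\eta\le R,\ y^\perp/\eta\le1\}$, it covers the time-one map $\varphi$ of $H$ on $M_\kappa$.

Thus $\Phi$ preserves $U_{\bs'}$ and $O_\bs$, and so $K'\subset U_{\bs'}$. Suppose that $P\in K$ and $\Phi(P)\in O_{\bs'}$. Then $P\in K\cap O_\bs$, so \eqref{eq:thin} holds at $P$. Moreover \eqref{eq:range} holds at both $P$ and $\Phi(P)$. Corollary \ref{cor:cell} now shows that \eqref{eq:thin}, with $\bs'$ in place of $\bs$, holds at $\Phi(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:squeezing}]
Since $dQ\geq j$, there is an $\bs$ with $|\bs|=j$. Let $K$ be given by Proposition \ref{prop:induction}. On $U_\bs\cap O_\bs$ we have $\sum_ay_a\le p$ by \eqref{eq:gap}, and hence $X\geq(r-1)p>0$. On the other hand, \eqref{eq:thin} says that $X\le\frac j{j+1}X$ on $K\cap O_\bs$. So $K\cap O_\bs$ is empty, and $K\subset\hZ_d(r)$.
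\end{proof}

\section{The Euler class obstruction}

In this section we prove Theorem \ref{thm:euler}. Now $z$ denotes a point of $\C^n$, and $\rho\cdot x:=\sum_i\rho_i\pi|z_i|^2$. Fix $k\geq1$ and let $\Gamma:=\Z/k$. We write $\mathrm H_\Gamma^*$ for Borel cohomology with integer coefficients.

\subsection{A finite dimensional action functional}
We consider loops in $W$ which wind $k$ times around $S^1$, and write them as
\[
\gamma(\tau)=(z(\tau),k\tau+\vartheta(\tau),p(\tau)),\qquad\tau\in\R/\Z.
\]
They correspond to loops $\zeta=(z,p+i\vartheta)=\sum_m\zeta_me^{2\pi im\tau}$ in $\C^{n+1}$, modulo adding integers to $\vartheta$. For a compactly supported Hamiltonian $H$ on $W$ the action is
\begin{equation}
\mathcal A_H(\zeta)=\int\gamma^*\Lambda-\int_0^1H(\gamma)\,d\tau=k\int_0^1p\,d\tau+\pi\sum_mm|\zeta_m|^2-\int_0^1H(\gamma)\,d\tau.
\end{equation}
Since $t$ is defined modulo $1$, it is invariant under the $\Gamma$-action generated by $\zeta\mapsto\zeta(\cdot+1/k)$.

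We use the saddle point reduction of \cite{AZ,CZ}. Fix a family of Hamiltonians with a common compact support and a common $C^2$-bound. Let $V$ be the space of trigonometric polynomials $\zeta$ of degree at most $M$, modulo $\Z$ as above. If $M$ is large, then for fixed $\zeta\in V$ the function $\zeta'\mapsto\mathcal A_H(\zeta+\zeta')$ is uniformly convex in the modes $m>M$ of $\zeta'$ and uniformly concave in the modes $m<-M$. It has a unique critical point, which is a min-max point. Let $a_H(\zeta)$ be the critical value. Then $a_H:V\to\R$ is $\Gamma$-invariant, it has Lipschitz gradient, and the following hold.
\begin{enumerate}
\item The critical points and values of $a_H$ are those of $\mathcal A_H$, that is, the $1$-periodic orbits of $H$ with winding number $k$ and their actions.
\item If $H\le K$ then $a_H\geq a_K$. In general $|a_H-a_K|\le\max|H-K|$.
\item Suppose that near the image of the loop $\zeta\in V$ the function $H$ is a polynomial of degree at most two in $(z,p)$. Then $\zeta'=0$ is the critical point, and $a_H=\mathcal A_H$ near $\zeta$.
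\item The difference $\nabla a_H-\nabla a_0$ is bounded.
\end{enumerate}
By (4), $\nabla a_H$ is large when the non-constant part of $\zeta$ is large. If the non-constant part is bounded and the mean of $(z,p)$ is large, then the loop misses the support of $H$, and $a_H=a_0$ near $\zeta$ by (3). The derivative of $a_0$ in the direction of the mean of $p$ is $k$. So $a_H$ satisfies the Palais--Smale condition, and $a_0$ has no critical points.

For $H\geq0$ we define the $\Z[u]/(ku)$-module
\begin{equation}
I(H):=\mathrm H_\Gamma^*\big(\{a_H\le0\},\{a_0\le-b\}\big),
\end{equation}
which does not depend on $b>0$. For $K\geq H$ there is a restriction map $I(K)\to I(H)$.

\begin{Lemma}\label{lem:invariance}
Let $H_s\geq0$, $s\in[0,1]$, be a smooth path such that $0$ is never a critical value of $a_{H_s}$. Then there is an isomorphism $I(H_0)\cong I(H_1)$ which commutes with the restriction maps from $I(K)$, for any $K$ with $K\geq H_s$ for all $s$. In particular, if the path is increasing then $I(H_1)\to I(H_0)$ is an isomorphism.
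\end{Lemma}

\begin{proof}
By compactness there is $\delta>0$ such that no $a_{H_s}$ has a critical value in $[-3\delta,0]$. If $\max|H_s-H_{s'}|\le\delta$, then
\[
\{a_{H_s}\le-3\delta\}\subset\{a_{H_{s'}}\le-2\delta\}\subset\{a_{H_s}\le-\delta\}\subset\{a_{H_{s'}}\le0\}\subset\{a_K\le0\}.
\]
Among the first three inclusions, the composition of two consecutive ones is an equivariant homotopy equivalence. Hence all three induce isomorphisms in cohomology. Now subdivide $[0,1]$.
\end{proof}

\subsection{Model Hamiltonians}
Fix a smooth convex function $\chi_0$ which vanishes on $(-\infty,0]$ and has slope $1$ on $[1,\infty)$. For $A,\varepsilon>0$ put
\[
f(p):=p-8\varepsilon(p-1)^2,\qquad\chi(v):=A\varepsilon\chi_0(v/\varepsilon),\qquad H_{\rho,A,\varepsilon}:=\chi\big(f(p)-\rho\cdot x\big).
\]
This function has compact support in the part of $SY$ over the closure of $\widehat{E_\rho}$. It increases with $A$, and it decreases with $\varepsilon$ and with each $\rho_i$. For small $\varepsilon$ and large $A$ it dominates any given function with compact support in the open cone over $\widehat{E_\rho}$.

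Assume that no $k\rho_i$ is an integer. Choose $A_0>k$ such that the intervals $[k\rho_i,A_0\rho_i]$ contain no integers. Then choose $\varepsilon_0\in(0,\frac12)$ with $A_0\varepsilon_0<k<A_0(1-\varepsilon_0)$. We can make the same choice for finitely many $\rho$. Put $H_\rho:=H_{\rho,A_0,\varepsilon_0}$.

\begin{Lemma}\label{lem:orbits}
For $A\geq A_0$ and $\varepsilon\le\varepsilon_0$, the Hamiltonian $H_{\rho,A,\varepsilon}$ has no orbit of winding number $k$ and action $0$. The orbits of $H_\rho$ with winding number $k$ and negative action form a single circle $C=\{z=0,\ p=p_0,\ \vartheta\text{ constant}\}$. Neither $p_0$ nor the action $c_0$ of $C$ depends on $\rho$.
\end{Lemma}

\begin{proof}
Along an orbit, $p$, $v:=f(p)-\rho\cdot x$ and $s:=\chi'(v)$ are constant. The orbit is $1$-periodic with winding number $k$ if and only if $sf'(p)=k$ and, for each $i$, either $z_i=0$ or $s\rho_i\in\Z$. In particular $s$, $v$ and $p$ are positive, and $z=0$ whenever $s\in[k,A_0]$. Since $f-pf'=8\varepsilon(p^2-1)$, the action is
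\begin{equation}\label{eq:action}
s\Big(v-\frac{\chi(v)}s-8\varepsilon(p^2-1)\Big),\qquad\text{where }\ 0\le v-\frac{\chi(v)}s\le\varepsilon.
\end{equation}
If the action is $0$, then $1\le p\le\frac{17}{16}$. So $1-\varepsilon\le f'(p)\le1$ and $k\le s<A_0$, and therefore $z=0$. But then $v=f(p)\geq1>\varepsilon$, which gives $s=A\geq A_0$. This is a contradiction.

Now consider an orbit of $H_\rho$ with negative action. By \eqref{eq:action} we have $p\geq1$. So $f'(p)\le1$ and $k\le s\le A_0$, and again $z=0$. The action is $kp-\chi(v)$, and thus $\chi(v)>k>A_0\varepsilon_0\geq\chi(\varepsilon_0)$. Hence $v>\varepsilon_0$ and $s=A_0$, and $p=p_0$ is determined by $f'(p_0)=k/A_0$. Such orbits do exist. Indeed, the function $kp-\chi(f(p))$ is negative at $p=1$, and its minimum on $[0,\infty)$ is a critical point.
\end{proof}

\begin{Lemma}\label{lem:thom}
The module $I(H_\rho)$ is free over $\Z[u]/(ku)$, with a basis consisting of a class $\tau_\rho$ and the product of $\tau_\rho$ with a generator of $\mathrm H^1(C)$. If $\rho''_i\le\rho_i$ and $k\rho_i''<1$ for all $i$, then the restriction $I(H_{\rho''})\to I(H_\rho)$ sends $\tau_{\rho''}$ to $\pm e_k(\rho)\tau_\rho$.
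\end{Lemma}

\begin{proof}
Near the orbits in $C$, the function $H_\rho$ equals $A_0(f(p)-\rho\cdot x)$ plus a constant. By property (3), near $C$ we have
\begin{equation}
a_{H_\rho}=c_0+\pi\sum_{i,m}(m+A_0\rho_i)|z_{i,m}|^2+\int_0^1\Big((p-p_0)\dot\vartheta+8A_0\varepsilon_0(p-p_0)^2\Big)d\tau,
\end{equation}
where $z_{i,m}$ are the Fourier coefficients of $z_i$. The integral is a quadratic form in $(p-p_0,\vartheta)$. It does not depend on $\rho$, and its kernel is the tangent line of $C$. So $C$ is a Morse--Bott critical manifold, fixed pointwise by $\Gamma$. Its negative normal space $N_\rho$ is the sum of a space independent of $\rho$ and the modes $z_{i,m}$ with $-M\le m<-\lfloor k\rho_i\rfloor$. The action of $\Gamma$ on $N_\rho$ extends to a circle action, so it preserves orientation.

There are no critical values below $c_0$. As in the proof of Lemma \ref{lem:invariance}, we may therefore replace $\{a_0\le-b\}$, for large $b$, by $\{a_{H_\rho}\le c_0-\delta\}$ in the definition of $I(H_\rho)$. Let $D_\rho\subset N_\rho$ be a small disc and let $\delta>0$ be sufficiently small. By equivariant Morse theory, restriction is an isomorphism
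\[
I(H_\rho)\cong\mathrm H^*_\Gamma\big(C\times(D_\rho,\partial D_\rho)\big).
\]
Let $\tau_\rho$ be the Thom class. This proves the first statement.

For discs of the same radius we have $D_\rho\subset D_{\rho''}$, and this inclusion is compatible with the isomorphisms above. The Thom class $\tau_{\rho''}$ restricts to $\tau_\rho$ times the Euler class of $N_{\rho''}/N_\rho$. This quotient is the sum of the modes $z_{i,-m}$ with $1\le m\le\lfloor k\rho_i\rfloor$, and the mode $z_{i,-m}$ has Euler class $-mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
Let $\Phi_s$ be the lift of the squeezing isotopy to $SY$. Choose $\rho''$ smaller than $\rho$ and $\rho'$, with $k\rho''_i<1$, and so small that $\widehat{E_{\rho''}}$ contains the support of the isotopy. Put $H_s:=H_\rho\circ\Phi_s^{-1}$. Since $\Phi_s$ preserves $\Lambda$ and winding numbers, all the $H_s$ have the same critical values. By Lemma \ref{lem:orbits}, $0$ is not one of them.

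The function $H_1$ has compact support in the open cone over $\widehat{E_{\rho'}}$. So we can choose $A\geq A_0$ and $\varepsilon\le\varepsilon_0$ such that
\[
K':=H_{\rho',A,\varepsilon}\geq H_1,\qquad K'':=H_{\rho'',A,\varepsilon}\geq H_s\quad\text{for all }s.
\]
Note that $K''\geq K'$. We now fix $M$ large enough for all the Hamiltonians involved.

By Lemmas \ref{lem:invariance} and \ref{lem:orbits}, the restrictions $I(K')\to I(H_{\rho'})$ and $I(K'')\to I(H_{\rho''})$ are isomorphisms. Let $\tau'$ and $\tau''$ be the preimages of the Thom classes. By Lemma \ref{lem:thom}, $\tau''$ restricts to $\pm e_k(\rho')\tau'$ in $I(K')$ and to $\pm e_k(\rho)\tau_\rho$ in $I(H_0)$. By Lemma \ref{lem:invariance}, the map $I(K'')\to I(H_0)$ factors as
\[
I(K'')\to I(K')\to I(H_1)\cong I(H_0).
\]
Hence $e_k(\rho)\tau_\rho\in e_k(\rho')I(H_0)$. Since $\tau_\rho$ is part of a basis, $e_k(\rho')$ divides $e_k(\rho)$.
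\end{proof}

\appendix
\section{Squeezing by small isotopies}\label{app}

In this appendix we prove Theorem \ref{thm:small}. Put $\rho:=1/R$ and write $\C^n=\C^j\times\C^d\ni(z,w)$. On $\Sigma:=\{\pi|z|^2=R\}\subset\C^j\times S^1$ consider the flow
\[
\psi_\tau(z,t):=(e^{2\pi i\rho\tau}z,\ t-\tau).
\]
A map $f:\Sigma\to\C^d$ has \emph{frequency} $\nu$ if $f\circ\psi_\tau=e^{2\pi i\nu\tau}f$.

\begin{Prop}\label{prop:second}
Suppose there are finitely many smooth maps $f_\nu:\Sigma\to\C^d$, with distinct frequencies $\nu\in(0,\rho)$, which have no common zero. Then $\hB^{2n}(R)$ can be squeezed into $\hZ_d(R)$ by arbitrarily $C^\infty$-small isotopies.
\end{Prop}

\begin{proof}
On $SY$ put $H_0:=\rho\pi|z|^2-p$ and $H:=H_0+\rho\pi|w|^2$. The closed ball is $\{H\le0\}$ and the cylinder is $\{H_0<0\}$. It suffices to find a small $\Phi$ with $H\circ\Phi>0$ on $\{H_0\geq0\}$, since then $\Phi^{-1}$ squeezes the ball. We check this on $\{p=1\}$. Outside any given neighborhood of $\Sigma\times\{w=0\}$ it holds for every sufficiently small $\Phi$.

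Extend $f_\nu$ to $\{z\neq0\}$ as $\sqrt p\,f_\nu(\sqrt{R/\pi}\,z/|z|,t)$, so that $X_{H_0}f_\nu=2\pi i\nu f_\nu$. Put $f:=\sum f_\nu$ and $h:=\sum(\rho-\nu)f_\nu$, and let $\langle\cdot,\cdot\rangle$ be the real inner product. The homogeneous function $H_1:=\langle-if,w\rangle$ has a Hamiltonian vector field with $w$-component $f$. One computes
\[
X_{H_1}H=-X_HH_1=2\pi\langle h,w\rangle,\qquad X_{H_1}X_{H_1}H=2\pi\langle h,f\rangle+O(|w|^2).
\]
For $\nu\neq\nu'$ we have $X_{H_0}\langle if_\nu,f_{\nu'}\rangle=2\pi(\nu'-\nu)\langle f_\nu,f_{\nu'}\rangle$. So there is a homogeneous function $H_2(z,t,p)$ with
\[
\pi\langle h,f\rangle-\frac\pi\rho|h|^2-X_{H_0}H_2=\frac\pi\rho\sum_\nu\nu(\rho-\nu)|f_\nu|^2=:\Delta>0.
\]
Let $\Phi$ be the time-one map of $\delta H_1+\delta^2H_2$, cut off outside a neighborhood of $\Sigma\times\{w=0\}$. Near $\Sigma\times\{w=0\}$, Taylor's formula gives
\begin{align*}
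H\circ\Phi&=H_0+\rho\pi|w|^2+2\pi\delta\langle h,w\rangle+\delta^2\big(\pi\langle h,f\rangle-X_{H_0}H_2\big)+O(\delta^2|w|^2+\delta^3)\\
&\geq H_0+\delta^2\Delta-O(\delta^3),
\end{align*}
where we completed the square in $w$. For small $\delta>0$ this is positive on $\{H_0\geq0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
The function $z_i^ae^{2\pi ibt}$, with integers $a\geq1$ and $b$, has frequency $a\rho-b$. If $R$ is irrational, infinitely many of these frequencies lie in $(0,\rho)$. If $R=k/q$ in lowest terms, then $q-1$ of them do, and $q\geq n/d$ means that $d(q-1)\geq j$. In both cases we can assign to the indices $i=1,\dots,j$ distinct pairs consisting of such a frequency and a standard basis vector of $\C^d$. Let $f_\nu$ be the sum, over the indices $i$ assigned to $\nu$, of the corresponding function times the corresponding basis vector. A common zero would have $z=0$, so Proposition \ref{prop:second} applies.

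Now let $R=6/5$. Let the generator of $\Z/6$ act on $S^{2j-1}$ by $e^{2\pi i\rho}$, which is a free action, and on $S^3\subset\C^2$ by $(e^{2\pi i/3},-1)$. We recall a construction going back to Conner and Floyd \cite{CF}. The normalization of $(w_1,w_2)\mapsto(w_1^4,w_2^3)$ is an equivariant self-map of $S^3$ of degree $12$. Modifying it near two free orbits, we obtain an equivariant self-map of degree $0$. Composing with this map makes every map to $S^3$ null-homotopic. So we can build an equivariant map $(\phi_{1/3},\phi_{1/2}):S^{2j-1}\to S^3$ by induction over the skeleta of a free cell decomposition, and we may take it to be smooth. Identify $S^{2j-1}$ with $\{\pi|z|^2=R\}$. Then
\[
f_\nu(z,t):=e^{-2\pi i\nu t}\phi_\nu(e^{2\pi i\rho t}z)\in\C\subset\C^d,\qquad\nu\in\{\tfrac13,\tfrac12\},
\]
are well defined on $\Sigma$, have frequency $\nu<\rho$, and have no common zero.
\end{proof}

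\end{document}
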